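\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem,hyperref}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\dv}{\operatorname{div}}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\newtheorem{remark}[lemma]{Remark}
\setlist{leftmargin=*}
\numberwithin{equation}{section}

\begin{document}
\title[Riesz transforms of one-forms]{Riesz transforms of one-forms and the complex Hessian under a lower Ricci bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

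\begin{abstract}
We prove that the Riesz transform $d\Delta^{-1/2}$ on $1$-forms is bounded on $L^p$ for all $1<p<\infty$ if the manifold has ${\rm Ric}\geq 0$ and Euclidean volume growth. No control of the curvature term on $2$-forms is needed. We also prove a local estimate for noncollapsed manifolds with Ricci curvature bounded below. In the K\"ahler case this gives the Calder\'on-Zygmund inequality for $i\partial\bar\partial u$ for all finite $p$, although the inequality for the real Hessian is false. The proof is a quantitative form of an idea of Conlon and Hein about harmonic $1$-forms of slow growth. The Taub-NUT metric shows that the volume hypothesis cannot be removed.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Background}
Let $(M^m,g)$ be a complete Riemannian manifold with Hodge Laplacian $\Delta=dd^*+d^*d$. The Riesz transform on $k$-forms, $R_k=d\Delta^{-1/2}$, is a contraction on $L^2$. The problem of deciding when it is bounded on $L^p$ goes back to Strichartz \cite{Str}. Bakry \cite{Bak} proved that $R_0$ is bounded for all $1<p<\infty$ if $\Ric\geq0$. His method extends to $R_k$ if the Weitzenb\"ock curvature is nonnegative in both degrees $k$ and $k+1$.

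The Ricci tensor is the Weitzenb\"ock curvature in degree $1$, and it gives no control in degree $2$. Thus $R_1$ is the borderline case. If $\Ric\geq0$, then $R_1$ is bounded for $1<p\leq2$ by Sikora \cite{Sik}; see also \cite{CD}. For $p>2$, the results that we know of require more of the curvature tensor, as in \cite{Bak}, or a smooth conical end, as in Guillarmou-Sher \cite{GS}.

The same threshold appears for the Calder\'on-Zygmund inequality $\|\nabla^2u\|_p\leq C\|\Delta u\|_p$, whose study on manifolds is developed in \cite{GP}. A lower Ricci bound suffices for $p\leq2$, up to a lower order term \cite{CCT}. For $p>2$ there are counterexamples even with positive sectional curvature \cite{DN,MV}. On a K\"ahler manifold, however, one usually only needs the $(1,1)$-part of the Hessian. Donaldson's Schauder estimate for cone metrics \cite{Don} is a model case in which this part is better behaved than the rest.

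Three Ricci-flat K\"ahler manifolds show what one can hope for. We verify these statements in Section \ref{s:ex}.

\begin{example}\label{ex:st}
Stenzel's metric on $T^*S^n$, $n\geq3$, has Euclidean volume growth. The real Calder\'on-Zygmund inequality fails on it for large $p$.
\end{example}

\begin{example}\label{ex:tn}
The Taub-NUT metric has cubic volume growth in real dimension $4$. Here even the inequality for $i\partial\bar\partial u$ fails, and $R_1$ is unbounded, for all $p\geq3$.
\end{example}

\begin{example}\label{ex:eh}
The Eguchi-Hanson metric carries a decaying harmonic $2$-form that is not exact. Hence no scale invariant $L^p$ estimate can hold for all closed $2$-forms.
\end{example}

\subsection{Results}
We show that the expected estimates hold once these three phenomena are excluded.

\begin{mainthm}\label{t:A}
Let $M^m$ be complete with $\Ric\geq0$ and $|B(x,r)|\geq vr^m$ for all $x$ and $r$, where $v>0$. Then, for all $1<p<\infty$ and all $\gamma\in C_c^\infty(\Lambda^1)$,
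$$\|d\Delta^{-1/2}\gamma\|_{L^p}\leq C(m,v,p)\|\gamma\|_{L^p}.$$
\end{mainthm}

Such manifolds can have unbounded curvature and infinite topological type \cite{Men}. The local counterpart of Theorem \ref{t:A} applies, for example, to noncollapsed families of compact manifolds.

\begin{mainthm}\label{t:B}
Let $M^m$ be complete with $\Ric\geq-(m-1)$ and $|B(y,1)|\geq v>0$ for all $y$. Let $\alpha$ be a smooth $1$-form and $\zeta$ a smooth $2$-form on $B(x,2)$ with $d^*d\alpha=d^*\zeta$. Then, for $2\leq p<\infty$,
$$\|d\alpha\|_{L^p(B(x,1))}\leq C(m,v,p)\big(\|\zeta\|_{L^p(B(x,2))}+\|\alpha\|_{L^2(B(x,2))}\big).$$
\end{mainthm}

\begin{mainthm}\label{t:C}
Let $M$ be a K\"ahler manifold of real dimension $m$.

{\rm (i)} Under the hypotheses on $M$ in Theorem \ref{t:B}, for $2\leq p<\infty$ and $u\in C^\infty(B(x,2))$,
$$\|i\partial\bar\partial u\|_{L^p(B(x,1))}\leq C(m,v,p)\big(\|\Delta u\|_{L^p(B(x,2))}+\|u\|_{L^2(B(x,2))}\big).$$

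{\rm (ii)} Under the hypotheses of Theorem \ref{t:A}, for $1<p<\infty$ and $u\in C_c^\infty(M)$,
$$\|i\partial\bar\partial u\|_{L^p}\leq C(m,v,p)\|\Delta u\|_{L^p}.$$
\end{mainthm}

Section \ref{s:ex} gives some consequences, including the $L^p$ Hodge decomposition in all degrees if $m\leq4$. We do not treat $p=\infty$, and we do not know whether the volume hypothesis is needed for $2<p<3$.\medskip

\noindent{\bf The main idea.} Cheeger and Tian \cite[Lemma 7.27]{CT} showed that a homogeneous harmonic $1$-form of rate in $[0,1)$ on a cone with $\Ric\geq0$ is exact. Conlon and Hein \cite[\S3]{CH} carried this over to asymptotically conical manifolds by subtracting exact forms one after another. Applying the result to $d^cu$, they found that subquadratic harmonic functions are pluriharmonic.

We use their idea towards small scales. Modulo exact forms, a harmonic $1$-form should vanish to almost first order at every point, however singular the geometry is there. This makes $d\alpha$ almost bounded. Section \ref{s:heat} proves this by heat flow, with an error that is controlled by entropy. Section \ref{s:int} converts the decay into $L^p$ bounds, and Section \ref{s:proofs} proves the theorems.\medskip

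\noindent{\bf Related work.} The closest earlier result is due to Chiu \cite{Chiu}. He extended the theorem of \cite{CH} to Ricci-flat manifolds of Euclidean volume growth. His tool is a Morrey estimate for $d\alpha$, where $\alpha$ is harmonic and the Ricci curvature is bounded on \emph{both} sides. Combined with \cite{CN}, it yields $L^p$ bounds for $d\alpha$ in that homogeneous, two-sided setting. His proof works on the smooth part of limit cones, which is not available to us.

The heat flow of $1$-forms and their weighted divergence have recently been used for K\"ahler-Ricci flows and shrinkers by Jian-Song \cite{JS} and Li-Zhang \cite{LZ}. The entropy formula below is due to Ni \cite{Ni}, and the functional inequalities for heat kernel measures are used in the spirit of Hein-Naber \cite{HN}. The real variable argument is that of Caffarelli-Peral \cite{CP}, in the form given to it by Shen \cite{Shen} and by Auscher-Coulhon-Duong-Hofmann \cite{ACDH}.

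\subsection{Preliminaries}

\subsubsection{Conventions}
We have $\Delta\geq0$, also on functions, and $P_s=e^{-s\Delta}$. The $L^2(M)$ inner product is $(\cdot,\cdot)$. If $B$ is a ball of radius $\rho$, then $kB$ is the concentric ball of radius $k\rho$, and
$$[F]_{p,B}=\Big(\rho^{-m}\int_B|F|^p\Big)^{1/p},\qquad \M F(y)=\sup_{0<\rho\leq1}[F]_{2,B(y,\rho)}.$$
Given a base point $x$, we write $B_r=B(x,r)$. In Sections \ref{s:heat}--\ref{s:proofs} and in the appendix, $M$ is complete and
\begin{equation}\label{e:standing}
\Ric^+:=\Ric+\tfrac1{10}g\geq0,\qquad |B(y,r)|\geq vr^m\quad\text{for all $y\in M$ and $r\leq1$}.
\end{equation}
This condition is preserved by $g\mapsto\rho^{-2}g$ for $\rho\leq1$. Constants $C$ may depend on $m$, $v$ and the exponents involved. By Bishop-Gromov, $|B(y,r)|\leq Cr^me^{Cr}$. Hence $\M$ is of weak type $(2,2)$ and bounded on $L^p$ for $p>2$.

\subsubsection{Heat kernel measures}
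Fix $x\in M$. Let $H_\sigma=H_\sigma(x,\cdot)$ be the scalar heat kernel and let $\nu_\sigma=H_\sigma\,d{\rm vol}$, a probability measure. We write $\|\cdot\|_{p,\sigma}$ for the norm of $L^p(\nu_\sigma)$ and $\langle\cdot,\cdot\rangle_\sigma$ for the inner product of $L^2(\nu_\sigma)$. We need three standard facts, all for $0<\sigma\leq1$.

First, by Li-Yau \cite{LY} and heat kernel comparison,
\begin{equation}\label{e:gauss}
C^{-1}\sigma^{-m/2}e^{-d(x,\cdot)^2/3\sigma}\leq H_\sigma\leq C\sigma^{-m/2}e^{-d(x,\cdot)^2/5\sigma}.
\end{equation}
Second, $P_s$ commutes with $d$ and $d^*$, and the Bochner formula gives
\begin{equation}\label{e:dom}
|P_s\gamma|\leq e^{s/10}P_s|\gamma|\quad\text{for $1$-forms $\gamma$ and all $s>0$}.
\end{equation}
Third, the heat semigroup is hypercontractive \cite{BBG}. If $\Ric\geq-K$ with $K>0$, then $\|P_{\sigma-\tau}u\|_{q',\tau}\leq\|u\|_{q,\sigma}$ whenever $1\leq\frac{q'-1}{q-1}\leq\frac{1-e^{-2K\sigma}}{1-e^{-2K\tau}}$. For $K=\frac1{10}$ and $4\tau\leq\sigma\leq1$, the last ratio exceeds $3$. Together with (\ref{e:dom}), this shows that
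\begin{equation}\label{e:hyper}
\|P_{\sigma-\tau}\gamma\|_{4,\tau}\leq e^{1/10}\|\gamma\|_{2,\sigma},\qquad\|P_{\sigma-\tau}\gamma\|_{2,\tau}\leq e^{1/10}\|\gamma\|_{4/3,\sigma}\qquad(4\tau\leq\sigma).
\end{equation}

\subsubsection{Elliptic tools}
We freely use the local Poincar\'e and mean value inequalities and the Cheng-Yau gradient estimate \cite{SY}, as well as cutoff functions with bounded gradient and Laplacian \cite{CC}. There are also compactly supported cutoffs $\phi_j\nearrow1$ with $\phi_j=1$ on $B_j$ and $|\nabla\phi_j|+|\Delta\phi_j|\leq C$ \cite{SY}. Finally, if $\xi$ is a $1$-form and $\chi$ is a Lipschitz cutoff, then integration by parts gives the Caccioppoli inequality
\begin{equation}\label{e:cacc}
\int\chi^2|d\xi|^2\leq C\int|\nabla\chi|^2|\xi|^2+2\int\chi^2|\xi||L\xi|,\qquad\text{for both $L=d^*d$ and $L=\Delta$}.
\end{equation}

\section{One-forms modulo exact forms}\label{s:heat}

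\subsection{Overview}
We prove two estimates for the distance from a $1$-form to the exact forms. In both of them, $\alpha\in C_c^\infty(\Lambda^1)$, $B=B(x,\rho)$ with $\rho\leq1$, and the infimum is over $\varphi\in C_c^\infty(M)$. The first is the decay estimate promised in the introduction.

\begin{prop}\label{p:decay}
For every $\mu\in(0,1)$,
$$\inf_\varphi\,[\alpha-d\varphi]_{2,B}\leq C_\mu\,\rho^{1-\mu}\Big(\|\alpha\|_{L^2(M)}+\sup_{0<\sigma\leq1}\|\Delta\alpha\|_{2,\sigma}\Big).$$
\end{prop}

The second is a Poincar\'e inequality with no loss in the exponent.

\begin{prop}\label{p:poincare}
We have
$$\inf_\varphi\,[\alpha-d\varphi]_{2,B}\leq C\rho\Big(\inf_B\M(d\alpha)+\|\alpha\|_{L^2(M)}+\|d\alpha\|_{L^2(M)}\Big).$$
\end{prop}

For a $1$-form $\alpha\in L^2(M)$, put
$$N_\tau(\alpha)=\inf_\varphi\|\alpha-d\varphi\|_{2,\tau}.$$
By (\ref{e:gauss}), the left-hand side in both propositions is at most $CN_{\rho^2}(\alpha)$. We estimate $N_\tau$ by duality. The advantage is that the heat flow preserves coclosed forms exactly, whereas it does not preserve the minimizer in the definition of $N_\tau$.

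\subsection{Energy and entropy}
Let $0<\tau\leq1$ and let $Z_\tau\in L^2(\nu_\tau)$ be a $1$-form. Then $W_\tau=H_\tau Z_\tau$ lies in $L^2(M)$. For $\tau<\sigma\leq1$, define
\begin{equation}\label{e:flow}
W_\sigma=P_{\sigma-\tau}W_\tau,\qquad Z_\sigma=W_\sigma/H_\sigma.
\end{equation}

\begin{lemma}\label{l:energy}
We have $\|Z_\sigma\|_{2,\sigma}\leq e^{1/10}\|Z_\tau\|_{2,\tau}$. Moreover, $\|Z_\sigma\|^2_{2,\sigma}$ is absolutely continuous in $\sigma$, and
\begin{equation}\label{e:energy}
\frac{d}{d\sigma}\|Z_\sigma\|_{2,\sigma}^2=-2\int\big(|\nabla Z|^2+\Ric(Z,Z)\big)\,d\nu_\sigma.
\end{equation}
\end{lemma}

\begin{proof}
By (\ref{e:dom}) and Cauchy-Schwarz, $H_\sigma|Z_\sigma|^2\leq e^{1/5}P_{\sigma-\tau}(H_\tau|Z_\tau|^2)$. This gives the first claim. The Bochner formula shows that
$$(\partial_\sigma+\Delta)(H|Z|^2)=-2H\big(|\nabla Z|^2+\Ric(Z,Z)\big).$$
Multiply by $\phi_j$ and integrate over space and time. The term containing $\Delta\phi_j$ tends to zero by the first claim. The right-hand side converges by monotone convergence, because $\Ric^+\geq0$.
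\end{proof}

Let $f=-\log H_\sigma$ and $S=\nabla^2f-\frac{g}{2\sigma}$. The tensor $S$ vanishes on a cone with apex $x$. Put
$$\Sigma(a,b)=\int_a^b\sigma\|S\|_{2,\sigma}^2\,d\sigma.$$
The next lemma is a form of Ni's entropy formula \cite{Ni}. We include a proof because the curvature of $M$ may be unbounded.

\begin{lemma}\label{l:entropy}
We have $\Sigma(0,1)\leq C$.
\end{lemma}

\begin{proof}
Let $E(\sigma)=\int f\,d\nu_\sigma-\frac m2\log\sigma$ and $I(\sigma)=\|df\|_{2,\sigma}^2$. By (\ref{e:gauss}), $|E|\leq C$. Integrating $(\partial_\sigma+\Delta)(Hf)=H|df|^2$ against $\phi_j$, we find that $E'=I-\frac m{2\sigma}$. In particular, $I$ is finite almost everywhere. We can therefore apply Lemma \ref{l:energy} with $W=dH$ and $Z=-df$, which gives
$$I'\leq-2\|\nabla^2f\|^2_{2,\sigma}+\tfrac15I.$$
Hence $e^{-\sigma/5}I$ is nonincreasing, and $\sigma I(\sigma)\leq C\int_{\sigma/2}^\sigma I\leq C$. Integration by parts shows that $\int{\rm tr}\,\nabla^2f\,d\nu_\sigma=I$ for almost every $\sigma$. Thus
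$$2\sigma\|S\|^2_{2,\sigma}=2\sigma\|\nabla^2f\|^2_{2,\sigma}-2I+\frac m{2\sigma}\leq-(\sigma I)'-E'+\frac{\sigma I}5.$$
It remains to integrate this inequality.
\end{proof}

\subsection{The Cheeger-Tian lemma with an error term}
We call (\ref{e:flow}) a \emph{test flow} starting at $\tau$ if $\|Z_\tau\|_{2,\tau}=1$ and $W_\tau$ is weakly coclosed. Every $W_\sigma$ is then coclosed. Consequently,
\begin{equation}\label{e:dual}
|(W_\sigma,\alpha)|\leq\|Z_\sigma\|_{2,\sigma}N_\sigma(\alpha).
\end{equation}
Conversely, if $N_\tau(\alpha)>0$, then orthogonal projection in $L^2(\nu_\tau)$ yields a test flow with $(W_\tau,\alpha)=N_\tau(\alpha)$. We say that this flow is \emph{dual to $\alpha$ at $\tau$}.

We identify $1$-forms with vector fields and write $\dv_f=\dv-\langle\nabla f,\cdot\rangle$. Let $\nabla^s$ and $\nabla^a$ denote the symmetric and antisymmetric parts of $\nabla$. Along a test flow, $\dv_fZ=0$. Commuting derivatives, we get for every $1$-form $\beta$ that
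$$\dv_f(\nabla_\beta Z)=\langle\nabla^sZ,\nabla^s\beta\rangle-\langle\nabla^aZ,\nabla^a\beta\rangle+(\Ric+\nabla^2f)(Z,\beta).$$
Suppose that $Z,\beta\in L^4(\nu_\sigma)$, that $S,\nabla Z,\nabla\beta\in L^2(\nu_\sigma)$, and that $\Ric^+(Z,Z)$ and $\Ric^+(\beta,\beta)$ lie in $L^1(\nu_\sigma)$. Integrating against $\phi_j\,d\nu_\sigma$ and letting $j\to\infty$ then gives
\begin{equation}\label{e:CT}
\Big(\frac1{2\sigma}-\frac1{10}\Big)\langle Z,\beta\rangle_\sigma=\langle\nabla^aZ,\nabla^a\beta\rangle_\sigma-\langle\nabla^sZ,\nabla^s\beta\rangle_\sigma-\int(\Ric^++S)(Z,\beta)\,d\nu_\sigma.
\end{equation}
For $\beta=Z$ on a cone with $\Ric\geq0$, this identity implies that $\|\nabla Z\|_{2,\sigma}^2\geq\frac1{2\sigma}\|Z\|_{2,\sigma}^2$. That inequality is the Gaussian version of the spectral gap behind \cite[Lemma 7.27]{CT}.

For a test flow, define
$$h(\sigma)=\frac\sigma\tau\|Z_\sigma\|^2_{2,\sigma},\qquad D(\sigma)=\int\big(|\nabla^sZ|^2+\Ric^+(Z,Z)\big)\,d\nu_\sigma.$$

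\begin{lemma}\label{l:key}
For every test flow starting at $\tau$ and all $\sigma\in[\tau,1]$,
\begin{equation}\label{e:h}
h(\sigma)\leq15\exp\Big(10\sqrt{\Sigma(\tau,\sigma)\log(\sigma/\tau)}\Big).
\end{equation}
Suppose in addition that $4\tau\leq T\leq1$ and $\Sigma(\tau,T)\log(T/\tau)\leq1$. Then, with a numerical constant $C$,
\begin{equation}\label{e:gain}
\int_{4\tau}^T\frac\sigma\tau D(\sigma)\,d\sigma\leq C,\qquad\|Z_\sigma\|^2_{4,\sigma}\leq C\frac\tau\sigma\quad(4\tau\leq\sigma\leq T).
\end{equation}
\end{lemma}

\begin{proof}
On $[\tau,4\tau]$ we have $h\leq4e^{1/5}\leq5$ by Lemma \ref{l:energy}. Now let $\sigma\geq4\tau$. For $\gamma\in C_c^\infty(\Lambda^1)$, the second inequality in (\ref{e:hyper}) gives
$$\langle Z_\sigma,\gamma\rangle_\sigma=(W_{\sigma/4},P_{3\sigma/4}\gamma)\leq e^{1/10}\|Z_{\sigma/4}\|_{2,\sigma/4}\|\gamma\|_{4/3,\sigma}.$$
By duality,
\begin{equation}\label{e:L4}
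\frac\sigma\tau\|Z_\sigma\|_{4,\sigma}^2\leq5h(\sigma/4).
\end{equation}
Together with Lemmas \ref{l:energy} and \ref{l:entropy}, this shows that (\ref{e:CT}) applies with $\beta=Z$ for almost every $\sigma\geq 4\tau$. Substituting the result into (\ref{e:energy}), we obtain
$$h'+4\frac\sigma\tau D=\frac25h-2\frac\sigma\tau\int S(Z,Z)\,d\nu_\sigma\leq\big(1+10\|S\|_{2,\sigma}\big)\max_{[\tau,\sigma]}h.$$
By Cauchy-Schwarz, $\int_\tau^\sigma\|S\|_{2,s}\,ds\leq\sqrt{\Sigma(\tau,\sigma)\log(\sigma/\tau)}$. Gronwall's lemma now gives (\ref{e:h}). Under the extra hypothesis, $h\leq C$ on $[\tau,T]$ and $\int_\tau^T\|S\|_{2,s}\,ds\leq1$. Then (\ref{e:gain}) follows from the last display and (\ref{e:L4}).
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:decay}]
Put $\tau=\rho^2$ and take the test flow dual to $\alpha$ at $\tau$. By Lemma \ref{l:entropy} and (\ref{e:h}), $\|Z_\sigma\|_{2,\sigma}\leq C_\mu(\tau/\sigma)^{(1-\mu)/2}$. Since $\frac d{d\sigma}(W_\sigma,\alpha)=-(W_\sigma,\Delta\alpha)$,
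$$N_\tau(\alpha)\leq\|Z_1\|_{2,1}\|\alpha\|_{2,1}+\int_\tau^1\|Z_\sigma\|_{2,\sigma}\|\Delta\alpha\|_{2,\sigma}\,d\sigma.$$
This proves the claim, because $H_1\leq C$.
\end{proof}

\subsection{The Poincar\'e inequality}
The loss $\mu$ comes from test flows that are nearly Killing, that is, from small $D$. But for such flows, (\ref{e:CT}) expresses $\langle Z,\beta\rangle_\sigma$ in terms of $d\beta$. We now exploit this. Fix $\alpha$ and $\rho$, and put
$$n(\tau)=\frac{N_\tau(\alpha)}{\sqrt\tau},\qquad\A=\sup_{s\geq\rho}\,[d\alpha]_{2,B(x,s)}.$$

\begin{lemma}\label{l:window}
There is a constant $A>1$ such that the following hold whenever $\rho^2\leq\tau\leq A^{-1}$.

{\rm (i)} We have $n(\tau)\leq2\sqrt A\,n(A\tau)+C\A$.

{\rm (ii)} If $\Sigma(\tau,A\tau)\leq1/\log A$, then $n(\tau)\leq\frac12n(A\tau)+C\A$.
\end{lemma}

\begin{proof}
Let $A=4^{K+2}$, with $K\in\mathbb N$ to be chosen, and let $T=A\tau$. In this proof, only the constants written as $C_A$ depend on $K$.

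(1) We first estimate the closed $2$-forms $\eta_s=P_sd\alpha$. Let $w=\tau^{-m/2}e^{-d(x,\cdot)/\sqrt\tau}$. Since $|\nabla w|\leq w/\sqrt\tau$, we have
$$\frac d{ds}\int w|\eta_s|^2=-2\int\langle d^*\eta_s,d^*(w\eta_s)\rangle\leq-\int w|d^*\eta_s|^2+\frac1\tau\int w|\eta_s|^2.$$
No curvature term appears here. Summing over dyadic annuli shows that $\int w|d\alpha|^2\leq C\A^2$. Also, $H_\sigma\leq C_Aw$ for $\sigma\in[\tau,T]$ by (\ref{e:gauss}). Therefore
\begin{equation}\label{e:gaffney}
\|\eta_s\|_{2,\sigma}\leq C_A\A\quad(s\leq T,\ \tau\leq\sigma\leq T),\qquad\int_0^T\|d^*\eta_s\|_{2,\tau}^2\,ds\leq C_A\A^2.
\end{equation}

(2) We may assume that $n(\tau)>0$. Take the test flow dual to $\alpha$ at $\tau$ and put $Q=(W_T,\alpha)$. Since $W_\tau$ is coclosed, (\ref{e:gaffney}) gives
\begin{equation}\label{e:Q}
N_\tau(\alpha)-Q=(W_\tau,\alpha-P_{T-\tau}\alpha)=\int_0^{T-\tau}(W_\tau,d^*\eta_s)\,ds\leq C_A\sqrt\tau\,\A.
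\end{equation}
By (\ref{e:dual}) and Lemma \ref{l:energy}, $Q\leq2N_T(\alpha)$. This proves (i).

(3) Now assume the hypothesis of (ii), and fix any number $\mathfrak n>n(T)$. By (\ref{e:gain}), one of the values $a=4^k\tau$, $1\leq k\leq K$, satisfies
\begin{equation}\label{e:pigeon}
\int_a^{4a}D(\sigma)\,d\sigma\leq\frac{C\tau}{Ka}.
\end{equation}
Note that $16a\leq T$. Put $\alpha'=P_{T-16a}\alpha$. Let $W'$ be the test flow dual to $\alpha'$ at $16a$, if there is one. Then $N_{16a}(\alpha')=(W'_T,\alpha)$. Hence (\ref{e:dual}) and (\ref{e:h}) show that $N_{16a}(\alpha')\leq C\sqrt a\,n(T)$. Choose $\varphi$ with $\|\alpha'-d\varphi\|_{2,16a}\leq C\sqrt a\,\mathfrak n$, and define
$$\beta_\sigma=P_{16a-\sigma}(\alpha'-d\varphi)\qquad(a\leq\sigma\leq16a).$$
Then $\langle Z_\sigma,\beta_\sigma\rangle_\sigma=Q$ and $d\beta_\sigma=\eta_{T-\sigma}$.

By (\ref{e:dom}), $\|\beta_\sigma\|_{2,\sigma}\leq C\sqrt a\,\mathfrak n$. The Bochner formula gives
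$$\frac d{d\sigma}\|\beta_\sigma\|^2_{2,\sigma}=2\int\big(|\nabla\beta|^2+\Ric(\beta,\beta)\big)\,d\nu_\sigma.$$
Here the terms containing derivatives of $\phi_j$ tend to zero because $\beta,\nabla\beta\in L^2(M)$ and $H_\sigma$ is bounded. Using (\ref{e:hyper}) as well, we conclude that
\begin{equation}\label{e:beta}
\int_a^{4a}\!\!\int\big(|\nabla\beta|^2+\Ric^+(\beta,\beta)\big)\,d\nu_\sigma\,d\sigma+\sup_{a\leq\sigma\leq4a}\|\beta_\sigma\|_{4,\sigma}^2\leq Ca\,\mathfrak n^2.
\end{equation}

(4) Integrate (\ref{e:CT}) over $\sigma\in[a,4a]$. The left-hand side has absolute value at least $\frac12|Q|$. We estimate the right-hand side in three parts.

$\bullet$ By (\ref{e:energy}) and (\ref{e:h}), $\int_a^{4a}\|\nabla Z\|_{2,\sigma}^2\,d\sigma\leq C\tau/a$. Since $|\nabla^a\beta|\leq|d\beta|$, (\ref{e:gaffney}) shows that the antisymmetric term contributes at most $C_A\sqrt\tau\,\A$.

$\bullet$ By Cauchy-Schwarz, (\ref{e:pigeon}) and (\ref{e:beta}), the symmetric term and the $\Ric^+$ term contribute at most $CK^{-1/2}\sqrt\tau\,\mathfrak n$.

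$\bullet$ We have $\int_a^{4a}\|S\|_{2,\sigma}\,d\sigma\leq C\sqrt{\Sigma(\tau,T)}\leq CK^{-1/2}$. By H\"older's inequality and the $L^4$ bounds in (\ref{e:gain}) and (\ref{e:beta}), the $S$ term also contributes at most $CK^{-1/2}\sqrt\tau\,\mathfrak n$.

Thus $|Q|\leq CK^{-1/2}\sqrt\tau\,\mathfrak n+C_A\sqrt\tau\,\A$. Fix $K$ so that $CK^{-1/2}\leq\frac12$ and let $\mathfrak n\searrow n(T)$. Part (ii) now follows from (\ref{e:Q}).
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:poincare}]
Let $\tau_j=A^j\rho^2$ for $0\leq j\leq l$, where $\tau_l\leq1<A\tau_l$. By Lemma \ref{l:entropy}, the hypothesis of Lemma \ref{l:window}(ii) fails for at most $C$ of the intervals $[\tau_j,\tau_{j+1}]$. We use (i) on those intervals and (ii) on all the others. Iteration gives
$$n(\rho^2)\leq Cn(\tau_l)+C\A\sum_{j\geq0}2^{-j}\leq C\big(\|\alpha\|_{L^2(M)}+\A\big).$$
If $z\in B$ and $s\geq\rho$, then $B(x,s)\subset B(z,2s)$. Hence $\A\leq C(\M(d\alpha)(z)+\|d\alpha\|_{L^2(M)})$.
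\end{proof}

\section{Higher integrability}\label{s:int}

\subsection{Overview}
The goal of this section is the following case of Theorem \ref{t:B}.

\begin{prop}\label{p:Lq}
For $2<q<\infty$ and every smooth $1$-form $\alpha$ on $B_4$,
\begin{equation}\label{e:Lq}
\|d\alpha\|_{L^q(B_1)}\leq C\big(\|\alpha\|_{L^2(B_4)}+\sup\nolimits_{B_4}|d^*d\alpha|\big).
\end{equation}
\end{prop}

We first prove this on balls that are almost Euclidean at all scales. Proposition \ref{p:decay} then allows us to sum over a covering of $B_1$ by such balls. Both steps use the Coulomb gauge.

\begin{lemma}\label{l:coulomb}
Let $R\in\{4,8\}$ and suppose that $\Ric\geq-\kappa$ with $0\leq\kappa\leq1$. Let $\alpha$ be a smooth $1$-form on $B_R$ with $\|\alpha\|_{L^2(B_R)}\leq1$ and $|d^*d\alpha|\leq1$. Then there is a $1$-form $\beta$ on $B_R$ with $d\beta=d\alpha$ and $\Delta\beta=d^*d\alpha$ such that
$$\sup_{B_{R-1/2}}|\beta|+\int_{B_{R-1/2}}\big(|\nabla\beta|^2+(\Ric+\kappa g)(\beta,\beta)\big)\leq C.$$
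\end{lemma}

\begin{proof}
Let $\beta$ be the component of $\alpha$ orthogonal to $dC_c^\infty(B_R)$ in $L^2(B_R)$. Then $\|\beta\|_{L^2}\leq1$, $d\beta=d\alpha$ and $d^*\beta=0$. Thus $\beta$ is smooth and $\Delta\beta=d^*d\alpha$. Since $\Delta|\beta|\leq1+|\beta|$ weakly, the mean value inequality bounds $|\beta|$ in the interior. The integral bound follows by integrating the Bochner formula against a cutoff.
\end{proof}

\subsection{Almost Euclidean balls}

\begin{definition}
A ball $B(y,\rho)$ with $\rho\leq1$ is \emph{$\epsilon$-flat} if the following holds after rescaling to $\rho=1$. We have $\Ric\geq-\epsilon$, and there are harmonic functions $u^1,\dots,u^m$ on $B(y,8)$ with
$$\sum_{j,k}\int_{B(y,8)}\big|\langle du^j,du^k\rangle-\delta_{jk}\big|\leq\epsilon.$$
\end{definition}

\begin{lemma}\label{l:approx}
There is a constant $C_1$ such that the following holds for all sufficiently small $\epsilon$. Let $B_1$ be $\epsilon$-flat, and let $\alpha$ be a smooth $1$-form on $B_8$ with $\|\alpha\|_{L^2(B_8)}\leq1$ and $|d^*d\alpha|\leq\epsilon$. Then $|d\alpha|\leq C_1+e$ on $B_1$, where $\|e\|_{L^2(B_1)}\leq C_1\epsilon^{1/4}$.
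\end{lemma}

\begin{proof}
The mean value inequality gives $|du^k|\leq C$ on $B_7$. Integrating the Bochner formula for $|du^k|^2-1$ against a cutoff with bounded Laplacian, we get
\begin{equation}\label{e:split}
\int_{B_6}\big(|\nabla^2u^k|^2+(\Ric+\epsilon g)(du^k,du^k)\big)\leq C\epsilon.
\end{equation}
Take $\beta$ from Lemma \ref{l:coulomb} with $\kappa=\epsilon$, and put $a_k=\langle\beta,du^k\rangle$. These functions are bounded on $B_6$, and
$$\Delta a_k=\langle\Delta\beta,du^k\rangle-2\langle\nabla\beta,\nabla^2u^k\rangle-2\Ric(\beta,du^k).$$
Apply Cauchy-Schwarz, using the nonnegative form $\Ric+\epsilon g$ for the last term. By (\ref{e:split}), this gives $\|\Delta a_k\|_{L^1(B_6)}\leq C\sqrt\epsilon$.

The $u^k$ are nonconstant, so $M\neq B_7$, and the Dirichlet Poincar\'e inequality holds on $B_5$. Let $b_k$ be the harmonic function on $B_5$ with $a_k-b_k\in W_0^{1,2}(B_5)$. Then $|b_k|\leq C$ by the maximum principle, and $|db_k|\leq C$ on $B_4$ by the gradient estimate. Moreover,
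$$\int_{B_5}|a_k-b_k|^2\leq C\int_{B_5}|d(a_k-b_k)|^2=C\int_{B_5}(a_k-b_k)\Delta a_k\leq C\sqrt\epsilon.$$

Now put $\xi=\beta-\sum b_k\,du^k$. The tensor $g-\sum du^k\otimes du^k$ has the same norm as the matrix $(\delta_{jk}-\langle du^j,du^k\rangle)$. It follows that $\|\xi\|^2_{L^2(B_4)}\leq C\sqrt\epsilon$. Since $b_k$ and $du^k$ are harmonic,
$$\Delta\xi=d^*d\alpha+2\sum\nabla_{\nabla b_k}du^k,\qquad\text{so}\qquad\|\Delta\xi\|_{L^2(B_4)}\leq C\sqrt\epsilon.$$
By (\ref{e:cacc}), $\|d\xi\|_{L^2(B_1)}\leq C\epsilon^{1/4}$. Finally, $d\alpha=\sum db_k\wedge du^k+d\xi$, and the sum is bounded.
\end{proof}

\begin{lemma}\label{l:flat}
For each $q>2$ there is an $\epsilon>0$ such that \eqref{e:Lq} holds whenever all balls $B(y,\rho)$ with $y\in B_2$ and $\rho\leq\frac1{10}$ are $\epsilon$-flat.
\end{lemma}

\begin{proof}
Normalize so that $\|\alpha\|_{L^2(B_4)}+\sup|d^*d\alpha|=1$. Let $\chi\in C_c^\infty(B_{7/2})$ be a cutoff equal to $1$ on $B_3$, and put $F=|d(\chi\alpha)|$. By (\ref{e:cacc}), $\|F\|_{L^2(M)}\leq C$.

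Let $B=B(y,\rho)$ be one of the balls in the statement, so that $8B\subset B_3$. By Proposition \ref{p:poincare} applied to $\chi\alpha$, there is a function $\varphi$ with
$$\Big(\rho^{-m}\int_{8B}|\alpha-d\varphi|^2\Big)^{1/2}\leq\rho\,\Theta,\qquad\Theta:=C_2\big(\inf_B\M F+1\big)+\epsilon^{-1}.$$
Here $C_2$ does not depend on $\epsilon$. Apply Lemma \ref{l:approx} to the metric $\rho^{-2}g$ and the form $(\alpha-d\varphi)/(\rho^2\Theta)$. This shows that $F\leq C_1\Theta+F_2$ on $B$, with $[F_2]_{2,B}\leq C_1\epsilon^{1/4}\Theta$.

We now use Lemma \ref{l:real} with the exponents $q<2q$ and with $F_1=C_1\Theta$. Its constant $C_0$ can be taken independent of $\epsilon$, and it determines a number $\delta$. Choose $\epsilon$ with $C_1C_2\epsilon^{1/4}\leq\delta$. The hypotheses then hold with $G$ equal to a constant, and the conclusion is (\ref{e:Lq}).
\end{proof}

\subsection{General balls}
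Let $r_\epsilon(y)$ be the supremum of all $r\leq1$ such that $B(z,\rho)$ is $\epsilon$-flat for all $z\in B(y,r)$ and $\rho\leq r$. This function is $1$-Lipschitz, and it is positive because $M$ is smooth. We will use the estimate
\begin{equation}\label{e:strat}
|\{y\in B_2:r_\epsilon(y)<r\}|\leq C_\epsilon r^{1/2}.
\end{equation}
It follows from two known results.

The first is Cheeger-Naber's volume estimate \cite[Theorem 1.3]{CN} for the top quantitative stratum. Let $0<\eta\leq\frac12$, and consider the points $y\in B_2$ for which no ball $B(y,s)$ with $r\leq s\leq1$ is $\eta s$-close to a Euclidean ball in the Gromov-Hausdorff sense. This set has volume at most $C_\eta r^{1/2}$.

The second is that, given $\epsilon$, there are $\eta,\theta>0$ such that $r_\epsilon(y)\geq\theta s$ whenever $B(y,s)$ is $\eta s$-close to a Euclidean ball. Indeed, by volume convergence \cite{Col} and Bishop-Gromov, all balls $B(z,\rho)$ with $d(y,z)$ and $\rho$ small compared to $s$ have almost Euclidean volume. Such balls are Gromov-Hausdorff close to Euclidean ones, and they carry the required harmonic functions \cite{Col,CC}.

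\begin{proof}[Proof of Proposition \ref{p:Lq}]
Normalize as in the proof of Lemma \ref{l:flat}, and take $\beta$ from Lemma \ref{l:coulomb}. Let $\chi\in C_c^\infty(B_{7/2})$ be a cutoff equal to $1$ on $B_3$, with bounded gradient and Laplacian. The form
$$\Delta(\chi\beta)=\chi\Delta\beta+(\Delta\chi)\beta-2\nabla_{\nabla\chi}\beta$$
is bounded pointwise on $B_3$ and is bounded in $L^2(M)$. If $y\in B_1$, then $H_\sigma(y,\cdot)\leq C$ outside $B_3$ for all $\sigma\leq1$. Proposition \ref{p:decay} with base point $y$ and $\mu=\frac1{4q}$ therefore gives
$$\inf_\varphi\,[\beta-d\varphi]_{2,B(y,\rho)}\leq C\rho^{1-\mu}\qquad(\rho\leq1).$$
Fix $\epsilon$ as in Lemma \ref{l:flat}, and put $r(y)=\frac14r_\epsilon(y)$. We apply that lemma to $\beta-d\varphi$ on $B(y,4r(y))$, after rescaling. The result is
$$[d\alpha]_{q,B(y,r(y))}\leq Cr(y)^{-\mu}.$$
By Vitali's lemma, $B_1$ is covered by balls $B(y_i,r(y_i))$, $y_i\in B_1$, such that the balls $B(y_i,r(y_i)/5)$ are disjoint. On the latter balls, $r_\epsilon\leq5r(y_i)$. Hence
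$$\int_{B_1}|d\alpha|^q\leq C\sum_ir(y_i)^{m-\frac14}\leq C\int_{B_2}r_\epsilon^{-1/4}\leq C,$$
where the last step uses (\ref{e:strat}).
\end{proof}

\section{Proofs of the main theorems}\label{s:proofs}

\subsection{A splitting criterion}
Theorems \ref{t:A} and \ref{t:B} both follow from the next statement. In each case, $\alpha_B$ will be the high frequency part of $\alpha$.

\begin{prop}\label{p:crit}
Let $p>2$, let $\alpha$ be a smooth $1$-form on $B_4$, and let $G\in L^p(B_3)$ be nonnegative. Suppose that for each $B=B(y,\rho)$ with $y\in B_2$ and $\rho\leq\frac1{10}$ there is a smooth $1$-form $\alpha_B$ on $4B$ such that
\begin{equation}\label{e:crit}
\rho^{-1}[\alpha_B]_{2,4B}+[d\alpha_B]_{2,4B}+\rho\sup_{4B}|d^*d(\alpha-\alpha_B)|\leq\inf_BG.
\end{equation}
Then $\|d\alpha\|_{L^p(B_1)}\leq C\big(\|G\|_{L^p(B_3)}+\|\alpha\|_{L^2(B_4)}+\|d\alpha\|_{L^2(B_4)}\big)$.
\end{prop}

\begin{proof}
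Let $\chi\in C_c^\infty(B_4)$ be a cutoff equal to $1$ on $B_3$. Put $F=|d(\chi\alpha)|$ and $G'=G+\|\alpha\|_{L^2(B_4)}+\|d\alpha\|_{L^2(B_4)}$. By Proposition \ref{p:poincare} and (\ref{e:crit}), there is a function $\varphi$ with
$$[\alpha-\alpha_B-d\varphi]_{2,4B}\leq C\rho\big(\inf_B\M F+\inf_BG'\big).$$
Proposition \ref{p:Lq}, rescaled and with $q=2p$, shows that $F_1=|d(\alpha-\alpha_B)|$ satisfies
$$[F_1]_{2p,B}\leq C\big(\inf_B\M F+\inf_BG'\big).$$
Also, $F_2=|d\alpha_B|$ satisfies $[F_2]_{2,B}\leq C\inf_BG'$. Now apply Lemma \ref{l:real}.
\end{proof}

Let $\psi$ be an even Schwartz function on $\R$ whose Fourier transform is supported in $[-1,1]$. By finite propagation speed for the wave equation \cite{CGT}, $\psi(t\sqrt\Delta)$ moves supports by at most $t$.

\begin{lemma}\label{l:mult}
Let $0<t\leq1$ and $z\in M$. For $\gamma\in C_c^\infty(\Lambda^1)$ and $\zeta\in C_c^\infty(\Lambda^2)$,
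$$|d^*d\,\psi(t\sqrt\Delta)\gamma|(z)\leq Ct^{-2}[\gamma]_{2,B(z,2t)},\qquad|d^*\psi(t\sqrt\Delta)\zeta|(z)\leq Ct^{-1}[\zeta]_{2,B(z,2t)}.$$
\end{lemma}

\begin{proof}
Fix an integer $k>m/4$. Write $(1+t^2\Delta)^{-k}$ as a multiple of $\int_0^\infty s^{k-1}e^{-s}P_{t^2s}\,ds$. By (\ref{e:gauss}) and (\ref{e:dom}), every $1$-form $\xi$ then satisfies
$$\sup|\xi|\leq Ct^{-m/2}\|(1+t^2\Delta)^k\xi\|_{L^2}.$$
Multiplying $\gamma$ and $\zeta$ by the characteristic function of $B(z,2t)$ does not change the left-hand sides in the lemma. Both are norms of $1$-forms, so the claim follows from the above inequality and the spectral theorem.
\end{proof}

\subsection{The local estimate}

\begin{proof}[Proof of Theorem \ref{t:B}]
By rescaling, covering and Bishop-Gromov, we may assume (\ref{e:standing}) and replace the radii $1$ and $2$ by $1$ and $6$. After cutting off $\zeta$, we may also assume that $\zeta\in C_c^\infty(B_6)$ and that the equation holds on $B_5$. Testing the equation with $\chi^2\alpha$ gives
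$$\|d\alpha\|_{L^2(B_4)}\leq C\big(\|\zeta\|_{L^2}+\|\alpha\|_{L^2(B_5)}\big).$$
This settles the case $p=2$.

For $p>2$, choose $\psi$ with $\psi(0)=1$ and put $\psi_1(\lambda)=(1-\psi(\lambda))/\lambda^2$. The functions $\lambda\psi_1$ and $\lambda^2\psi_1$ are bounded. Since $(1-\cos s\lambda)/\lambda^2=\int_0^s(s-t)\cos(t\lambda)\,dt$, the Fourier transform of $\psi_1$ is again supported in $[-1,1]$. For $B$ as in Proposition \ref{p:crit}, define
$$\alpha_B=\rho^2d^*\psi_1(\rho\sqrt\Delta)\zeta.$$
This form is coclosed. Hence $d^*d\alpha_B=\Delta\alpha_B=d^*\zeta-d^*\psi(\rho\sqrt\Delta)\zeta$, and so
$$d^*d(\alpha-\alpha_B)=d^*\psi(\rho\sqrt\Delta)\zeta\quad\text{on }4B.$$
The restriction of $\alpha_B$ to $4B$ depends only on $\zeta|_{6B}$. By the spectral theorem and Lemma \ref{l:mult}, the left-hand side of (\ref{e:crit}) is at most $C[\zeta]_{2,6B}\leq C\inf_B\M\zeta$. We conclude by applying Proposition \ref{p:crit} with $G=C\M\zeta$.
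\end{proof}

\subsection{The Riesz transform}

\begin{proof}[Proof of Theorem \ref{t:A}]
For $1<p\leq2$, Sikora's theorem \cite{Sik} applies. It requires volume doubling and an on-diagonal bound for the heat kernel on $1$-forms, and both follow from $\Ric\geq0$.

Let $p>2$. Every rescaling of $g$ satisfies (\ref{e:standing}). Choose $\psi$ with $\int_0^\infty\psi=1$, and put
$$\alpha^t=\int_0^t\psi(s\sqrt\Delta)\gamma\,ds=\Delta^{-1/2}\Psi(t\sqrt\Delta)\gamma,\qquad\Psi(\lambda)=\int_0^\lambda\psi.$$
The map $\gamma\mapsto\alpha^t$ moves supports by at most $t$, and $t^{-1}\|\alpha^t\|_{L^2}+\|d\alpha^t\|_{L^2}\leq C\|\gamma\|_{L^2}$.

We apply Proposition \ref{p:crit} with $\alpha=\alpha^1$ and $\alpha_B=\alpha^\rho$. The first two terms of (\ref{e:crit}) are at most $C[\gamma]_{2,6B}$. If $z\in4B$, then Lemma \ref{l:mult} gives
$$|d^*d(\alpha^1-\alpha^\rho)|(z)\leq C\int_\rho^1s^{-2}[\gamma]_{2,B(z,2s)}\,ds\leq\frac C\rho\Big(\inf_B\M\gamma+\|\gamma\|_{L^2(B_6)}\Big).$$
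Here we used that $B(z,2s)\subset B(z',7s)\cap B_6$ for all $z'\in B$ and $s\in[\rho,1]$. It follows that
$$\|d\alpha^1\|_{L^p(B_1)}\leq C\big(\|\M\gamma\|_{L^p(B_3)}+\|\gamma\|_{L^p(B_6)}\big).$$
Sum the $p$-th powers over a covering of $M$ by unit balls with bounded overlap. This gives $\|d\alpha^1\|_{L^p}\leq C\|\gamma\|_{L^p}$. By scaling, $\|d\alpha^t\|_{L^p}\leq C\|\gamma\|_{L^p}$ for all $t$, with the same constant.

There are no nonzero $L^2$ harmonic $1$-forms on $M$, by the Bochner formula. Thus $d\alpha^t\to d\Delta^{-1/2}\gamma$ in $L^2$ as $t\to\infty$. Fatou's lemma finishes the proof.
\end{proof}

\subsection{The complex Hessian}

\begin{proof}[Proof of Theorem \ref{t:C}]
Let $\mathcal J\gamma=-\gamma\circ J$ and $d^cu=\mathcal Jdu$, so that $dd^cu=2i\partial\bar\partial u$. The operator $\mathcal J$ commutes with $\Delta$. We also have $d^*d^cu=0$ and $d^*(u\omega)=-d^cu$. Hence
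$$d^*d(d^cu)=\Delta d^cu=d^c\Delta u=-d^*\big((\Delta u)\omega\big).$$
Part (i) now follows from Theorem \ref{t:B} with $\alpha=d^cu$ and $\zeta=-(\Delta u)\omega$. We apply it on slightly smaller balls, and bound $\|du\|_{L^2}$ there by the scalar Caccioppoli inequality.

For (ii), observe that $R_0\Delta u=\Delta^{1/2}du$. Therefore
\begin{equation}\label{e:factor}
dd^cu=R_1\,\mathcal J\,R_0\,\Delta u.
\end{equation}
Here $R_0$ is bounded on $L^p$ by \cite{Bak}, and $R_1$ is bounded by Theorem \ref{t:A}.
\end{proof}

\section{Consequences and examples}\label{s:ex}

\subsection{Consequences}

\begin{corollary}
Let $M$ be as in Theorem \ref{t:A} and let $1<p<\infty$. The $L^2$ projection onto the closure of the exact $2$-forms is bounded on $L^p$. If $m\leq4$, then $R_k$ and the three Hodge projections are bounded on $L^p$ in every degree $k$.
\end{corollary}

\begin{proof}
We take $R_k$ to be zero on harmonic forms. The projections onto exact and coexact $k$-forms are $R_{k-1}R_{k-1}^*$ and $R_k^*R_k$. Both $R_0$ and $R_1$ are bounded for all $p$, and hence so are their adjoints. Finally, $R_{m-1-k}=\pm*R_k^**$, where the Hodge star is defined locally. If $m\leq4$, this covers all degrees.
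\end{proof}

The Liouville theorem of Conlon-Hein and Chiu is recovered by scaling, now without assuming a conical end or Ricci-flatness.

\begin{corollary}
Let $M$ be K\"ahler and as in Theorem \ref{t:A}. Then every harmonic function $u=O(r^{2-\epsilon})$, $\epsilon>0$, is pluriharmonic.
\end{corollary}

\begin{proof}
Theorem \ref{t:C}(i) gives $\|i\partial\bar\partial u\|_{L^p(B_R)}\leq CR^{m/p-\epsilon}$. Take $p>m/\epsilon$ and let $R\to\infty$.
\end{proof}

\begin{corollary}
If $M$ is hyper-K\"ahler, then Theorem \ref{t:C} holds with $\nabla^2u$ in place of $i\partial\bar\partial u$.
\end{corollary}

\begin{proof}
A symmetric $2$-tensor that is anti-invariant under $I$ and $J$ is invariant under $K=IJ$. Hence $|\nabla^2u|$ is bounded by a constant times the sum of the norms of the three complex Hessians.
\end{proof}

\begin{corollary}
Let $M$ be compact K\"ahler with $\Ric\geq-(m-1)$, volume at least $v$ and diameter at most $D$. Let $\theta$ be a closed real $(1,1)$-form with harmonic representative $\theta_H$. Then $\|\theta_H\|_{L^p}\leq C(m,v,D,p)\|\theta\|_{L^p}$ for $2\leq p<\infty$.
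\end{corollary}

\begin{proof}
Write $\theta_H=\theta+dd^cu$ with $\int u=0$. The trace of $\theta_H$ is constant, so $\Delta u$ is the trace of $\theta$ minus its average. The Poincar\'e inequality bounds $\|u\|_{L^2}$ by $C\|\Delta u\|_{L^2}$. Now apply Theorem \ref{t:C}(i) on a bounded number of balls.
\end{proof}

\subsection{The three examples}

\subsubsection{Stenzel}
On the affine quadric of complex dimension $n\geq3$, the harmonic function $u={\rm Re}\,z_1$ grows at rate $\frac n{n-1}$ with respect to Stenzel's metric; see \cite[\S5]{CH}. This rate exceeds $1$, so $\nabla^2u\not\equiv0$. Let $u_R$ be obtained by cutting off $u$ between the radii $R$ and $2R$. Then
$$\|\Delta u_R\|_{L^p}\leq CR^{\frac{2n}p-\frac{n-2}{n-1}}.$$
This tends to zero if $p>\frac{2n(n-1)}{n-2}$, while $\|\nabla^2u_R\|_{L^p}$ stays bounded away from zero. Thus Theorem \ref{t:C} is false for the real Hessian.

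\subsubsection{Taub-NUT}
The metric is $V|dx|^2+V^{-1}\vartheta^2$, where $x\in\R^3$, $V=1+\frac1{2|x|}$ and $\vartheta$ is a connection form. The function $x_1$ is harmonic. For the complex structure whose moment map it is, it is not pluriharmonic \cite[Remark 3.10]{CH}.

Let $u_R=x_1\phi(\log|x|/\log R)$, where $\phi=1$ on $(-\infty,1]$ and $\phi=0$ on $[2,\infty)$. Then $\Delta u_R$ is supported in $\{R\leq|x|\leq R^2\}$, and $|\Delta u_R|\leq C/(|x|\log R)$. Hence $\|\Delta u_R\|_{L^p}\to0$ for all $p\geq3$, but $\|i\partial\bar\partial u_R\|_{L^p}$ stays bounded away from zero. By (\ref{e:factor}) and Bakry's theorem, $R_1$ is unbounded on $L^p$ for $p\geq3$. In particular, $\Ric\geq0$ alone does not imply Theorem \ref{t:A}.

\subsubsection{Eguchi-Hanson}
Let $\eta\neq0$ be the $L^2$ harmonic $2$-form. Suppose that the estimate $\|\eta\|_{L^p(B_1)}\leq C\|\eta\|_{L^2(B_2)}$ held for some $p>2$, with one constant for all blowdowns of the metric. Then $\|\eta\|_{L^p(B_R)}\leq CR^{4/p-2}\to0$, which is absurd. Thus Theorem \ref{t:B} concerns exact forms in an essential way.

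\appendix
\section{A real variable lemma}

The following lemma is an adaptation of \cite{CP,Shen} to manifolds satisfying (\ref{e:standing}).

\begin{lemma}\label{l:real}
Let $2<p<q<\infty$ and $C_0\geq1$. There is a number $\delta=\delta(m,v,p,q,C_0)>0$ with the following property. Let $F\in L^2(M)$ and $G\in L^p(B_3)$ be nonnegative. Suppose that on every ball $B=B(y,\rho)$ with $y\in B_2$ and $\rho\leq\frac1{10}$ we have $F\leq F_1+F_2$, where
$$[F_1]_{q,B}\leq C_0\big(\inf_B\M F+\inf_BG\big),\qquad[F_2]_{2,B}\leq\delta\inf_B\M F+\inf_BG.$$
Then $\|F\|_{L^p(B_1)}\leq C\big(\|F\|_{L^2(M)}+\|G\|_{L^p(B_3)}\big)$, with $C=C(m,v,p,q,C_0)$.
\end{lemma}

\begin{proof}
We may assume that $\|F\|_{L^2(M)}+\|G\|_{L^p(B_3)}=1$. Let $K>7^{m/2}$, $\lambda_0\geq1$ and $\delta\leq1$ be constants to be fixed, and put $\lambda_k=K^k\lambda_0$. The open set $U_k=\{\M F>\lambda_k\}$ has volume at most $C\lambda_k^{-2}$. By (\ref{e:standing}), if $\lambda_0$ is large, then every point of $U_k$ lies within distance $s_k=C\lambda_k^{-2/m}$ of $M\setminus U_k$. Choose $\lambda_0$ so that $\sum s_k\leq\frac1{60}$, and put
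$$E_k=U_k\cap B(x,2-s_0-\dots-s_{k-1}).$$

Consider the balls $B(y,d(y,M\setminus U_k))$ with $y\in E_{k+1}$. They are contained in $E_k$. By Vitali's lemma, there is a disjoint subfamily $\{B^i\}$, with radii $\rho_i$, such that the balls $5B^i$ cover $E_{k+1}$. The closure of $B^i$ contains a point $z_i$ with $\M F(z_i)\leq\lambda_k$.

If $y\in5B^i$ and $\rho_i\leq\rho\leq1$, then $B(y,\rho)\subset B(z_i,7\rho)$. Hence $[F]_{2,B(y,\rho)}\leq7^{m/2}\lambda_k<\lambda_{k+1}$. When $7\rho>1$, this uses $\|F\|_{L^2}\leq1$. It follows that
$$5B^i\cap U_{k+1}\subset\{\M(F1_{6B^i})>\lambda_{k+1}\}.$$
Now there are two cases. If $\inf_{6B^i}G>\delta\lambda_k$, then $5B^i\subset B_3\cap\{G>\delta\lambda_k\}$. If not, we apply the hypothesis to $6B^i$ and use the weak type $(q,q)$ and $(2,2)$ bounds for $\M$. This gives
$$|5B^i\cap U_{k+1}|\leq C\big((C_0/K)^q+\delta^2\big)|B^i|.$$
Since $q>p$, we can fix $K$ and then $\delta$ so that the right-hand side is at most $\frac12K^{-p}|B^i|$. Summing over $i$, we obtain
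$$\lambda_{k+1}^p|E_{k+1}|\leq\tfrac12\lambda_k^p|E_k|+\lambda_{k+1}^p|B_3\cap\{G>\delta\lambda_k\}|.$$
Therefore $\sum\lambda_k^p|E_k|\leq C(1+\|G\|^p_{L^p(B_3)})\leq C$. This bounds $\M F$ in $L^p(B_1)$, and $F\leq C\M F$ almost everywhere.
\end{proof}

\end{document}
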